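\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\K}{\mathcal K}
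\DeclareMathOperator{\Hess}{Hess}

\title[Positive curvature from groups of higher rank]{Positive sectional curvature on exotic spheres from compact Lie groups of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the construction of positively curved homotopy spheres from \(S^3\)-actions to all compact connected Lie groups \(G\) without a factor of type \(E_6\), \(E_7\) or \(E_8\). Glue two linear \(G\)-disks by an equivariant diffeomorphism that preserves every orbit. If the representation has enough fixed directions, the resulting homotopy sphere has a metric of strictly positive sectional curvature. For \(\Sp(n)\), it suffices to have \(n-1\) fixed directions. The metric is a Cheeger deformation along a chain of subgroups, whose parameters are governed by functions with pairwise obtuse gradients. As applications, we obtain positive sectional curvature on the exotic Kervaire spheres of dimensions \(17\), \(21\), \(37\), \(45\) and \(53\), and on every even multiple of the Milnor sphere in dimensions \(19\), \(27\) and \(35\).
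\end{abstract}

\maketitle

\section{Introduction and results}

Exotic spheres test how far curvature depends on the smooth structure. Some admit no metric of positive scalar curvature \cite{Hi}, whereas those bounding parallelisable manifolds have positive Ricci curvature \cite{Wr}. Until recently, nonnegative sectional curvature was known on exotic spheres only in dimension seven \cite{GM,GZ,GKS}. The Kervaire spheres were natural candidates in higher dimensions because they carry actions of cohomogeneity one. However, Grove, Verdiani, Wilking and Ziller showed that the exotic ones have no nonnegatively curved metric invariant under these actions \cite{GVWZ}.

In 2026, He, Liu and Yau \cite{HLY} constructed positively curved metrics on all homotopy \(7\)-spheres by gluing two quotient disks. Galaz-Garc\'ia \cite{GG} applied their method to Speran\c ca's bundles \cite{Sp} and obtained the exotic \(8\)-sphere and the \(10\)-spheres of order three. By a result of Deng, Hu and Zhang \cite[Proposition~5.1]{DHZ}, the method works for every orthogonal representation of \(S^3\) and every conjugation-equivariant transition function; see \cite[Remark~4.4]{GG}. It has since given half of the homotopy \(11\)-spheres \cite{DHZ}, the \(9\)-spheres with vanishing \(\alpha\)-invariant, including the Kervaire \(9\)-sphere \cite{CDNZ,HLY9}, and all \(13\)-spheres \cite{CDN}. Positively curved exotic spheres are also known in infinitely many dimensions congruent to \(3\) modulo \(4\) \cite{GG2} and in infinitely many even dimensions \cite{Even}. Liu, Liu and Yau \cite{LLY} allow a second transition function for the same \(S^3\)-action and obtain strongly positive curvature.

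The curvature estimates behind this method use the positive curvature of the group \(S^3\) itself. We show how to work with groups of higher rank, which contain flat tori.

Write \(\Theta_d\) for the group of oriented homotopy \(d\)-spheres and \(bP_{d+1}\) for the subgroup of those bounding parallelisable manifolds. This subgroup is generated by the Milnor sphere when \(d\equiv3\pmod4\), \(d\ge7\), and by the Kervaire sphere when \(d\equiv1\pmod 4\) \cite{KM}. The Kervaire sphere is exotic if \(d+3\) is not a power of two \cite{Br69}.

\begin{theoremA}
The exotic Kervaire spheres of dimensions \(17\), \(21\), \(37\), \(45\) and \(53\) carry smooth metrics of strictly positive sectional curvature.
\end{theoremA}

\begin{theoremB}
For \(d=19\), \(27\) and \(35\), every element of the index-two subgroup \(2\,bP_{d+1}\) of \(bP_{d+1}\) carries a smooth metric of strictly positive sectional curvature.
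\end{theoremB}

\begin{corollaryC}
At least half of the oriented homotopy \(27\)-spheres admit positive sectional curvature.
\end{corollaryC}

To our knowledge, the Kervaire spheres of dimensions \(21\), \(37\), \(45\) and \(53\) were not known to admit nonnegative sectional curvature. Theorem~B gives \(130\,816\) oriented classes in dimension \(19\) and \(33\,550\,336\) in dimension \(27\). The corresponding counts in \cite{GG2,LLY} are \(32\,704\) and \(1\,048\,448\).

These statements follow from a general theorem, which is the main result of the paper. Let \(G\) be a compact connected Lie group. A \emph{positive chain} of length \(k\) is a sequence of closed connected subgroups
\[
1=G_0\subsetneq G_1\subsetneq\dots\subsetneq G_k=G
\]
such that, for some bi-invariant metric on \(G\), each normal homogeneous space \(G_i/G_{i-1}\) is a circle or has positive sectional curvature. The spheres \(\Sp(i)/\Sp(i-1)\), \(\SU(i)/\SU(i-1)\) and \(\SO(i)/\SO(i-1)\) have this property \cite{Be}. Hence \(\Sp(n)\), \(\SU(n+1)\) and \(\SO(n+1)\) have positive chains of length \(n\). The quotients \(\mathrm G_2/\SU(3)\) and \(\mathrm F_4/\mathrm{Spin}(9)\) have it too, so every \(G\) without a factor of type \(E_6\), \(E_7\) or \(E_8\) has a positive chain.

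A \emph{twist} of a \(G\)-manifold is an equivariant diffeomorphism that maps each orbit to itself.

\begin{theoremD}
Let \(G\) have a positive chain of length \(k\ge1\), and let \(V\) be an orthogonal representation of \(G\) with \(\dim V\ge2\) and
\[
\dim V^G\ge k-1.
\]
Then, for every twist \(\sigma\) of \(S(V)\), the homotopy sphere
\[
\Sigma_\sigma=D(V)\cup_\sigma D(V)
\]
carries a smooth metric of strictly positive sectional curvature.
\end{theoremD}

If \(\theta\colon S(V)\to G\) is smooth and conjugation-equivariant, then \(x\mapsto\theta(x)^{-1}x\) is a twist. For \(G=S^3\) we have \(k=1\), the condition on \(V^G\) is empty, and Theorem~D recovers \cite[Theorem~4.1]{GG} together with its extension to arbitrary representations. Our proof uses neither that result nor a gluing theorem. Quotients of this kind for general \(G\) were studied by Cavenaghi and Speran\c ca \cite{CS}, with a view to positive Ricci curvature and almost nonnegative sectional curvature.

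We retain the central idea of He, Liu and Yau: the orbits are made small, and concavity of their size supplies the curvature of mixed planes. In higher rank, a single size function gives negative curvature on the flats of an orbit, through the Gauss equation. We therefore use a separate function for each step of the chain. When the gradients of these functions are pairwise obtuse and have very different lengths, the Gauss term becomes positive on the flats. Suitable linear functions on a long convex hypersurface provide such a system, and the fixed directions of \(V\) make room for them. Deformations along subgroups with constant parameters go back to Cheeger \cite{Ch} and Eschenburg \cite{Es}.

The twists needed for Theorems~A and~B come from biaxial actions of \(\Sp(n)\). We use the pullback construction and the periodicity of surgery invariants familiar from the work of Bredon, Davis and Hsiang on such actions \cite{Bre,Da,DH}, and we prove the statement we need. These twists exist for every \(n\ge2\). It is the hypothesis on \(V^G\), which we have not been able to remove, that limits the dimensions in Theorems~A and~B; see Remark~\ref{rem:limit}.

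Section~\ref{sec:twists} shows which curvature information survives a twist. Section~\ref{sec:cheeger} gives a positivity criterion for deformations along a chain, and Section~\ref{sec:construction} uses it to prove Theorem~D. In Section~\ref{sec:biaxial} we construct the biaxial twists, identify their homotopy spheres, and deduce the remaining results.

\section{Twists, invariant metrics, and their orbit spaces}\label{sec:twists}

A twist changes an invariant metric but does not change the geometry of the orbit space. In this section we turn that observation into estimates that hold at singular orbits as well as principal ones. For closely related results on lifting curvature bounds, see Searle and Wilhelm \cite{SW}.

Fix a bi-invariant metric \(Q\) on \(G\), and let \(M\) be a \(G\)-manifold without boundary. We write \(Z^*\) for the action field of \(Z\in\fg\). An invariant metric \(g\) defines a map
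\[
\mu\colon TM\longrightarrow\fg,
\qquad
Q(\mu(X),Z)=g(X,Z^*).
\]
A vector \(X\) is \emph{horizontal} if \(\mu(X)=0\). Let \(g^{-1}\) denote the dual metric on \(T^*M\). For a subalgebra \(\fh\subset\fg\), put
\[
\mathcal C_{\fh}=\sum_e e^*\otimes e^*,
\]
where \(e\) runs through a \(Q\)-orthonormal basis of \(\fh\). This tensor does not depend on \(g\). The \emph{Cheeger deformation} \(g_t\) is given by
\[
g_t^{-1}=g^{-1}+t\,\mathcal C_{\fg}.
\]
It makes the action map \((M\times G,g+t^{-1}Q)\to(M,g_t)\) a Riemannian submersion. Horizontal vectors and their lengths do not depend on \(t\).

\begin{definition}[Transverse equality]
Two invariant metrics \(g\) and \(g'\) are \emph{transversely equal} if
\[
g^{-1}(df_1,df_2)=(g')^{-1}(df_1,df_2)
\]
for all smooth invariant functions \(f_1,f_2\).
\end{definition}

Cheeger deformations of \(g\) are transversely equal to \(g\). So is the pullback of \(g\) by a twist, since a twist fixes every invariant function. The relation is also preserved by convex combinations of dual metrics whose coefficients are invariant functions.

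\begin{proposition}\label{prop:transverse}
Let \(g\) and \(g'\) be transversely equal, and let \(\kappa>0\).
\begin{enumerate}
\item If \(\psi\) is invariant and \(\Hess_g\psi\ge\kappa g\), then \(\Hess_{g'}\psi\ge\kappa g'\) on \(g'\)-horizontal vectors.
\item If \(\sec_g\ge\kappa\) and \(N\subset M\) is compact, then, for all large \(t\), every horizontal two-plane of \(g'_t\) over \(N\) has positive sectional curvature.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the strata.}
Let \(M_H\) be the set of points with isotropy group exactly \(H\). It is open in the fixed set of \(H\), so it is totally geodesic for every invariant metric. The group \(N_G(H)/H\) acts freely on \(M_H\); let \(B_H\) be the quotient. The horizontal vectors of the submersion \(M_H\to B_H\) are the \(H\)-fixed horizontal vectors of \(M\).

Gradients of invariant functions are vectors of this kind. By the slice theorem, every germ of a smooth function on \(B_H\) comes from an invariant function on \(M\). Hence \(g\) and \(g'\) induce the same metric on \(B_H\). For this metric, the hypothesis of (1) gives \(\Hess\psi\ge\kappa\), and the hypothesis of (2) gives \(\sec\ge\kappa\) by O'Neill's formula. From now on all metric quantities refer to \(g'\).

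\emph{Step 2: the Hessian.}
Let \(X\) be horizontal at \(p\), let \(H=G_p\), and put \(c(s)=\exp(sX)\). This geodesic is horizontal. For small \(s>0\), the isotropy group of \(c(s)\) is the stabiliser \(H_X\), which fixes \(c'(s)\). Step~1 gives \(\Hess\psi(c',c')\ge\kappa|c'|^2\) for these \(s\). Letting \(s\to0\) proves (1).

\emph{Step 3: the limit of the Cheeger deformation.}
Let \(X,Y\) be orthonormal and horizontal at \(p\). O'Neill's formula for the action map gives
\[
\sec_{g'_t}(X,Y)=\sec(X,Y)+3\max_{Z\ne0}
\frac{\langle\nabla_XZ^*,Y\rangle^2}{|Z^*(p)|^2+t^{-1}|Z|^2}.
\]
This is nondecreasing in \(t\). Denote its limit by \(S(X,Y)\). The limit is \(+\infty\) unless \(\langle\nabla_XZ^*,Y\rangle=0\) for all \(Z\in\fh\), where \(H=G_p\). In that case
\[
S(X,Y)=\sec(X,Y)+3|\alpha|^2,
\]
where \(\alpha\) is the linear form \(Z^*(p)\mapsto\langle\nabla_XZ^*,Y\rangle\) on \(T_p(Gp)\).

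We claim that \(S\ge\kappa\). Descending chains of closed subgroups terminate, so we may assume the claim at all points whose isotropy group is a proper subgroup of \(H\). We may also assume that \(S(X,Y)\) is finite. If \(H\) fixes \(X\) and \(Y\), then O'Neill's formula for \(M_H\to B_H\) shows that \(S(X,Y)\) is at least a sectional curvature of \(B_H\), and the claim follows.

Otherwise, after exchanging \(X\) and \(Y\) if necessary, \(H_X\ne H\). Write
\[
\fh=\fh_X\oplus\mathfrak a,
\qquad
\fg=\fh\oplus\mathfrak b,
\]
and work in a parallel frame along \(c(s)=\exp(sX)\). The fields \(Z^*\) with \(Z\in\fh_X\) vanish along \(c\). For \(Z\in\mathfrak a\), the Jacobi field \(Z^*\) vanishes at \(s=0\), so
\begin{equation}\label{eq:jacobi}
Z^*=sE_Z+O(s^3),
\qquad
\nabla_{c'}Z^*=Z^*/s+O(s^2),
\end{equation}
with \(E_Z=\nabla_XZ^*\). The map \(Z\mapsto E_Z\) is injective on \(\mathfrak a\). Its image is normal to the orbit \(Gp\), because \(H\) preserves the normal space. The tangent space of the orbit through \(c(s)\) is spanned by the vectors \(Z^*/s\), \(Z\in\mathfrak a\), and \(Z^*\), \(Z\in\mathfrak b\). As \(s\to0\), it converges to the orthogonal sum
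\[
\{E_Z:Z\in\mathfrak a\}\oplus T_p(Gp).
\]
Since \(S(X,Y)\) is finite, \(Y\) is orthogonal to this sum. We can therefore choose horizontal unit vectors \(Y(s)\perp c'(s)\) converging to \(Y\).

Let \(\alpha_s\) be the linear form associated with \(c'(s),Y(s)\). By \eqref{eq:jacobi}, \(\alpha_s(Z^*/s)=O(s)\) for \(Z\in\mathfrak a\), while \(\alpha_s(Z^*)\to\alpha(Z^*)\) for \(Z\in\mathfrak b\). Thus \(|\alpha_s|\to|\alpha|\), and
\[
S(X,Y)=\lim_{s\to0}S(c'(s),Y(s))\ge\kappa
\]
by the induction hypothesis. This proves the claim.

The horizontal orthonormal pairs over \(N\) form a compact set. By the claim, it is covered by the increasing family of open sets \(\{\sec_{g'_t}>0\}\). This proves (2).
\end{proof}

\section{Cheeger deformations along a positive chain}\label{sec:cheeger}

We now deform along all the groups of a positive chain at once, with parameters that depend on the point. For large parameters, positivity reduces to one explicit inequality on a special set of planes.

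Fix a positive chain, and take for \(Q\) the bi-invariant metric in its definition. Put
\[
\fm_i=\fg_i\cap\fg_{i-1}^\perp .
\]
For \(u\in\fg\), let \(u_i\) be its component in \(\fm_i\), and let \(P_iu=u_1+\dots+u_i\) be its projection to \(\fg_i\). By the curvature formula for normal homogeneous spaces, positivity of the chain means that linearly independent elements of \(\fm_i\) never commute.

\begin{definition}[Flat pair]
A pair \(u,v\in\fg\) is \emph{flat} if \([P_iu,P_iv]=0\) for every \(i\).
\end{definition}

For \(u,v\in\fg\), set
\[
\omega_{ii}=u_i\wedge v_i,
\qquad
\omega_{ij}=u_i\otimes v_j-v_i\otimes u_j\quad(i<j),
\]
so that \(|u\wedge v|^2=\sum_{i\le j}|\omega_{ij}|^2\). The next lemma is the reason for using obtuse gradients.

\begin{lemma}\label{lem:obtuse}
There is a constant \(\lambda\ge1\), depending only on the chain and on \(Q\), with the following property. Let \(A>0\) and
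\begin{equation}\label{eq:weights}
A_i=A\lambda^{k-i}\qquad(1\le i\le k).
\end{equation}
If \(b_{ii}\le1\) and \(b_{ij}\le-1/k\) for \(i<j\), then every flat pair satisfies
\[
-\frac14\sum_{i\le j}A_iA_jb_{ij}|\omega_{ij}|^2\ge A^2|u\wedge v|^2 .
\]
\end{lemma}

\begin{proof}
Subtracting \([P_{j-1}u,P_{j-1}v]=0\) from \([P_ju,P_jv]=0\) gives
\[
[u_j,v_j]=-\sum_{i<j}\bigl([u_i,v_j]-[v_i,u_j]\bigr).
\]
The \(i\)-th summand is the image of \(\omega_{ij}\) under the bracket. By compactness of the Grassmannian of two-planes in \(\fm_j\), the norm \(|u_j\wedge v_j|\) is bounded by a constant multiple of \(|[u_j,v_j]|\). Hence there is a constant \(C_0\) with
\[
|\omega_{jj}|^2\le C_0\sum_{i<j}|\omega_{ij}|^2
\qquad\text{for each }j.
\]
In particular, \(|u\wedge v|^2\le(1+C_0)\sum_{i<j}|\omega_{ij}|^2\), where the sum is now over all pairs. Take \(\lambda=k(4+5C_0)\). Since \(A_i\ge\lambda A_j\) for \(i<j\), and \(A_j\ge A\),
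\[
-\sum_{i\le j}A_iA_jb_{ij}|\omega_{ij}|^2
\ge\sum_{i<j}\Bigl(\frac\lambda k-C_0\Bigr)A_j^2|\omega_{ij}|^2
\ge4A^2|u\wedge v|^2.\qedhere
\]
\end{proof}

Let \(M\) be a closed \(G\)-manifold with an invariant metric \(g\) and smooth invariant functions \(\varphi_1,\dots,\varphi_k\). Put \(\varphi_{k+1}=0\). For large \(t\), the functions
\[
f_i=t+\varphi_i-\varphi_{i+1}
\]
are positive, and we define a metric \(\widetilde g\) by
\begin{equation}\label{eq:deformation}
\widetilde g^{-1}=g^{-1}+\sum_{i=1}^kf_i\,\mathcal C_{\fg_i}.
\end{equation}

We write \(\K_g(X,Y)=g(R(X,Y)Y,X)\) for the sectional-curvature numerator. Choose an orthonormal basis \(\mathcal E_i\) of each \(\fm_i\). Given \(X,Y\in T_pM\), put
\[
u=\mu(X),\qquad v=\mu(Y),\qquad Z_e=Q(v,e)X-Q(u,e)Y,
\]
and define
\begin{equation}\label{eq:Kinfty}
\K_\infty(X,Y)=\K_g(X,Y)
+\frac12\sum_i\sum_{e\in\mathcal E_i}\Hess\varphi_i(Z_e,Z_e)
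-\frac14\sum_{i\le j}\langle\nabla\varphi_i,\nabla\varphi_j\rangle|\omega_{ij}|^2 .
\end{equation}
Hessians, gradients and their inner products are taken with respect to \(g\). A change of basis of the plane multiplies every term by the square of its determinant. We call the plane \emph{critical} if \(u,v\) is a flat pair; this does not depend on the basis either.

\begin{proposition}\label{prop:criterion}
Let \(N\subset M\) be compact, and suppose that \(\K_\infty>0\) on every critical plane over \(N\). Then \(\widetilde g\) has positive sectional curvature at all points of \(N\) for all sufficiently large \(t\).
\end{proposition}

\begin{proof}
Give \(M\times G_1\times\dots\times G_k\) the multiply warped metric
\[
g+\sum_ir_i^2\,Q|_{G_i},\qquad r_i=f_i^{-1/2},
\]
and consider the map
\[
\Pi(p,a_1,\dots,a_k)=a_1a_2\cdots a_k\,p .
\]
Let \(\xi\) be a covector on \(M\). The \(M\)-component of \(\Pi^*\xi\) has squared norm \(g^{-1}(\xi,\xi)\). Its \(G_i\)-component has squared norm \(f_i\,\mathcal C_{\fg_i}(\xi,\xi)\), because \(f_i\) is invariant and \(a_1\cdots a_{i-1}\in G_i\). Thus \(\Pi\) is a Riemannian submersion onto \((M,\widetilde g)\). Its horizontal vectors at \((p,1,\dots,1)\) are
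\[
\widehat X=\bigl(X,f_1P_1\mu(X),\dots,f_kP_k\mu(X)\bigr),
\qquad X\in T_pM.
\]
By O'Neill's formula, it suffices to show that \(\K(\widehat X,\widehat Y)>0\) for all \(g\)-orthonormal pairs \(X,Y\) over \(N\).

For a symmetric form \(T\) on \(T_pM\) and \(a,b\in\fg\), abbreviate
\[
T\{a,b\}=T(X,X)|b|^2-2T(X,Y)Q(a,b)+T(Y,Y)|a|^2 .
\]
The warped-product formulas \cite{BO} give the curvature numerator of two vectors \((X,U_1,\dots,U_k)\) and \((Y,V_1,\dots,V_k)\) as
\begin{align*}
\K_g(X,Y)&-\sum_ir_i(\Hess r_i)\{U_i,V_i\}+\frac14\sum_ir_i^2|[U_i,V_i]|^2\\
&-\sum_{i,j}r_ir_j\langle\nabla r_i,\nabla r_j\rangle
\bigl(|U_i|^2|V_j|^2-Q(U_i,V_i)Q(U_j,V_j)\bigr).
\end{align*}
Substitute \(U_i=f_iP_iu\) and \(V_i=f_iP_iv\), and use
\[
r_if_i^2\nabla r_i=-\frac12\nabla f_i,
\qquad
-r_if_i^2\Hess r_i=\frac12\Hess f_i-\frac{3}{4f_i}\,df_i\otimes df_i .
\]
The derivatives of \(f_i\) do not depend on \(t\), and
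\[
\sum_i(\varphi_i-\varphi_{i+1})Q(P_ia,P_ib)=\sum_i\varphi_iQ(a_i,b_i)
\qquad(a,b\in\fg).
\]
We obtain
\[
\K(\widehat X,\widehat Y)=\K_\infty(X,Y)
+\frac14\sum_if_i^3\,|[P_iu,P_iv]|^2+O(t^{-1}),
\]
uniformly on the compact set of orthonormal pairs over \(N\).

The function \(\beta=\sum_i|[P_iu,P_iv]|^2\) is nonnegative, and \(\K_\infty>0\) where \(\beta=0\). By compactness, \(\K_\infty+C\beta\ge c\) for some constants \(C,c>0\). Since \(f_i\to\infty\) uniformly as \(t\to\infty\), the proposition follows.
\end{proof}

\section{The construction for groups of higher rank}\label{sec:construction}

We verify the hypothesis of Proposition~\ref{prop:criterion} on two regions. The first is a collar containing the twist. There we only control horizontal directions, and we must take the functions \(\varphi_i\) large. The second is the rest of the sphere, whose shape is chosen afterwards to accommodate these functions. The two regions play the roles of the southern and northern fillings in \cite{HLY,GG}. Throughout, \(A_i\) is given by \eqref{eq:weights}.

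\subsection{The twisted region}

\begin{proposition}\label{prop:twisted}
Let \(g\) be an invariant metric, let \(\psi_1,\dots,\psi_k\) be invariant functions, and let \(N\) be a compact set over which:
\begin{enumerate}
\item every horizontal two-plane has positive sectional curvature;
\item each \(\Hess\psi_i\) is positive on nonzero horizontal vectors;
\item \(|\nabla\psi_i|\le1\), and \(\langle\nabla\psi_i,\nabla\psi_j\rangle\le-1/k\) for \(i\ne j\).
\end{enumerate}
If \(A\) is sufficiently large and \(\varphi_i=A_i\psi_i\), then \(\K_\infty>0\) on every critical plane over \(N\).
\end{proposition}

\begin{proof}
By (1), (2) and compactness, there are constants \(c,C>0\) such that
\[
\K_g(X,Y)\ge c-C(|u|^2+|v|^2),
\qquad
\Hess\psi_i(Z,Z)\ge c|Z|^2-C|\mu(Z)|^2
\]
for all orthonormal pairs \(X,Y\) and all vectors \(Z\) over \(N\). Summing over the orthonormal basis \(\bigcup_i\mathcal E_i\) of \(\fg\), we have
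\[
\sum_e|Z_e|^2=|u|^2+|v|^2,
\qquad
\sum_e|\mu(Z_e)|^2=2|u\wedge v|^2 .
\]
On a critical plane, (3) and Lemma~\ref{lem:obtuse} bound the last term of \eqref{eq:Kinfty} from below by \(A^2|u\wedge v|^2\). Therefore
\[
\K_\infty(X,Y)\ge c+\Bigl(\frac{cA}2-C\Bigr)(|u|^2+|v|^2)
+\bigl(A^2-C\lambda^{k-1}A\bigr)|u\wedge v|^2 .
\]
Both coefficients are positive for large \(A\).
\end{proof}

\subsection{A long convex hypersurface}

By the hypothesis of Theorem~D, we may write
\[
V=\R^{k-1}\oplus U,
\]
with \(G\) acting trivially on the first summand. Choose a basis \(w_1,\dots,w_k\) of Euclidean \(\R^k\) with
\[
|w_i|=1,\qquad\langle w_i,w_j\rangle=-1/k\quad(i\ne j).
\]
Such a basis exists because this Gram matrix is positive definite. Write points of \(\R^k\) as \(y=\sum_is_iw_i\). Fix a smooth, proper, convex function \(h\colon\R^k\to[0,\infty)\) that vanishes near the origin. For small \(\delta\ge0\), set
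\[
\Phi_\delta(y,x)=|x|^2+\sum_{i=1}^ke^{-s_i}+h(\delta y),
\qquad
M_\delta=\Phi_\delta^{-1}(1)\subset\R^k\oplus U .
\]

The Hessian of \(\Phi_\delta\) is positive definite, and \(\Phi_\delta\) takes values below \(1\). Hence \(M_\delta\) is a smooth invariant convex hypersurface whose induced metric \(g\) has positive sectional curvature. It is compact for \(\delta>0\). Inside any given bounded set, it coincides with \(M_0\) once \(\delta\) is small.

On \(M_\delta\), put
\[
\psi_i=\langle w_i,y\rangle,
\qquad
\rho=|\nabla\Phi_\delta|,
\qquad
p_i=-d\Phi_\delta(w_i)=e^{-s_i}-\delta\,dh_{\delta y}(w_i),
\]
where \(\nabla\Phi_\delta\) is the Euclidean gradient. Let \(B\) be the restriction of the Euclidean Hessian of \(\Phi_\delta\) to \(TM_\delta\). The second fundamental form is \(B/\rho\), so
\begin{equation}\label{eq:hypersurface}
\begin{gathered}
\K_g(X,Y)=\frac{B(X,X)B(Y,Y)-B(X,Y)^2}{\rho^2},\\
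\Hess\psi_i=\frac{p_i}{\rho^2}\,B,
\qquad
\langle\nabla\psi_i,\nabla\psi_j\rangle=\langle w_i,w_j\rangle-\frac{p_ip_j}{\rho^2}.
\end{gathered}
\end{equation}
On \(M_0\), every \(p_i\) is positive. There the functions \(\psi_i\) have positive definite Hessians and satisfy condition (3) of Proposition~\ref{prop:twisted}.

\begin{proposition}\label{prop:convex}
Fix \(A>0\) and put \(\varphi_i=A_i\psi_i\). For all sufficiently small \(\delta>0\), we have \(\K_\infty>0\) on every critical plane of \((M_\delta,g)\).
\end{proposition}

\begin{proof}
On \(M_\delta\) we have \(|x|\le1\), \(e^{-s_i}\le1\) and \(h(\delta y)\le1\). In particular, \(\delta y\) stays in a fixed compact set. Hence there is a constant \(C_1\), independent of \(\delta\), such that for small \(\delta\)
\begin{equation}\label{eq:pbound}
-C_1\delta\le p_i\le2,
\qquad
p_ip_j\ge-2C_1\delta .
\end{equation}
Choose \(L\) with \(|Z^*(x)|\le L|Z||x|\) for \(Z\in\fg\) and \(x\in U\). If \(X_U\) is the \(U\)-component of a tangent vector \(X\), then
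\[
|\mu(X)|^2\le L^2|X_U|^2\le L^2B(X,X).
\]

Take a \(B\)-orthonormal basis \(X,Y\) of a critical plane. Then
\[
\rho^2\K_g(X,Y)=1,
\qquad
\sum_eB(Z_e,Z_e)=|u|^2+|v|^2\le2L^2,
\qquad
|u\wedge v|^2\le L^4 .
\]
Insert \eqref{eq:hypersurface} into \eqref{eq:Kinfty}. By Lemma~\ref{lem:obtuse}, the terms containing \(\langle w_i,w_j\rangle\) have nonnegative sum. Discarding them and using \eqref{eq:pbound}, we get
\begin{align*}
\rho^2\K_\infty(X,Y)
&\ge1+\frac12\sum_iA_ip_i\sum_{e\in\mathcal E_i}B(Z_e,Z_e)
+\frac14\sum_{i\le j}A_iA_jp_ip_j|\omega_{ij}|^2\\
&\ge1-C_1\delta\Bigl(A_1L^2+\frac12A_1^2L^4\Bigr).
\end{align*}
This is positive for small \(\delta\).
\end{proof}

\subsection{Proof of Theorem~D}

It remains to insert the twist into \(M_\delta\). We choose the collar metric first, then \(A\), then \(\delta\), and finally \(t\).

\begin{proof}
\emph{Step 1: the collar.}
Choose a point \(o\in\R^k\oplus0\) with \(\Phi_0(o)<1\), and let \(\mathbf e\) be the unit vector in the direction \(-\sum_iw_i\). The ray from \(o\) in this direction meets \(M_0\) transversely. Radial projection from \(o\) is equivariant, and it identifies a compact piece of \(M_0\) with a closed spherical cap about \(\mathbf e\) in
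\[
S(\R^k\oplus U)=S(\R\mathbf e\oplus V).
\]
For small \(\delta>0\), this piece also lies in \(M_\delta\), and radial projection identifies all of \(M_\delta\) with the sphere. Using polar coordinates about \(\mathbf e\), fix an annulus
\[
\mathcal A=S(V)\times(-2,2)
\]
inside the cap, and put \(N=S(V)\times[-1,1]\). The restrictions of \(g\) and \(\psi_i\) to \(\mathcal A\) do not depend on \(\delta\). They satisfy \(\sec_g\ge\kappa\) and \(\Hess\psi_i\ge\kappa g\) for some \(\kappa>0\).

\emph{Step 2: the twisted sphere.}
Cover \(M_\delta\) by two invariant open disks that intersect in \(\mathcal A\), and reglue them along \(\mathcal A\) by \(\sigma\times\mathrm{id}\). The result is \(\Sigma_\sigma\). It inherits the \(G\)-action. It also inherits the functions \(\psi_i\), since \(\sigma\times\mathrm{id}\) is a twist.

The two disks induce the metrics \(g\) and \((\sigma\times\mathrm{id})^*g\) on \(\mathcal A\). Interpolate between their duals over \(S(V)\times[-\frac12,\frac12]\), using a cutoff function of the second coordinate. This gives an invariant metric \(g'\) on \(\Sigma_\sigma\). On \(\mathcal A\), it is transversely equal to \(g\) and independent of \(\delta\). Near the closure \(N'\) of \(\Sigma_\sigma\setminus N\), the data \((g',\psi_i)\) and the action are locally isomorphic to those of \(M_\delta\).

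\emph{Step 3: the parameters.}
Apply Proposition~\ref{prop:transverse}(2) on \(\mathcal A\) to find \(t_0\) such that \(g''=g'_{t_0}\) has positive curvature on horizontal planes over \(N\). On \(\mathcal A\), the metric \(g''\) is again transversely equal to \(g\). Hence condition (2) of Proposition~\ref{prop:twisted} holds by Proposition~\ref{prop:transverse}(1), and condition (3) holds because it holds for \(g\).

Choose \(A\) by Proposition~\ref{prop:twisted}, and put \(\varphi_i=A_i\psi_i\). Then \((g'',\varphi_i)\) satisfies the hypothesis of Proposition~\ref{prop:criterion} over \(N\). Neither \(t_0\) nor \(A\) depends on \(\delta\). Now choose \(\delta>0\) by Proposition~\ref{prop:convex}. Then \((g',\varphi_i)\) satisfies the same hypothesis over \(N'\). So does \((g',\varphi_i+t_0)\), since \(\K_\infty\) involves only derivatives of the functions.

Finally, \((g'')^{-1}=(g')^{-1}+t_0\mathcal C_{\fg}\). The deformation \eqref{eq:deformation} of \((g'',\varphi_i)\) is therefore the same metric \(\widetilde g\) as the deformation of \((g',\varphi_i+t_0)\). For large \(t\), the first description shows that \(\widetilde g\) is positively curved on \(N\), and the second shows that it is positively curved on \(N'\).
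\end{proof}

\begin{remark}[Symmetry]
The metric \(\widetilde g\) is invariant under the elements of \(G\) that normalise every \(G_i\). For the standard chain in \(\Sp(n)\), this subgroup contains \(\Sp(1)^n\). The metric is in general not invariant under \(G\).
\end{remark}

\section{Homotopy spheres from biaxial actions}\label{sec:biaxial}

We now construct twists for \(G=\Sp(n)\), \(n\ge2\), and identify their homotopy spheres. We use the following facts from simply connected surgery \cite{KM,Br72}.

A degree-one normal map of even dimension \(r\), which is a homotopy equivalence on the boundary, has a surgery obstruction. For \(r\equiv0\pmod4\) this is one eighth of the difference of signatures. For \(r\equiv2\pmod4\) it is the Kervaire invariant in \(\Z/2\). The obstruction is invariant under normal cobordism, additive under gluing along homotopy equivalences, and zero for a homotopy equivalence. By the product formulas \cite[Chapter~III, \S5]{Br72}, it is unchanged by taking the product with \(\CP^{2j}\), which has signature one and odd Euler characteristic. If the target is a disk of dimension at least six and the obstruction is \(s\), then the boundary of the source is \(s\) times the Milnor or Kervaire sphere.

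\subsection{The biaxial representation}

Let \(U\) be the space of quaternionic \(n\times2\) matrices, with \(\Sp(n)\) acting by left multiplication. It has real dimension \(8n\). Identify \(\R^5\) with the traceless quaternionic Hermitian \(2\times2\) matrices, normed so that \(z\) has eigenvalues \(\pm|z|\). Define the invariant map
\[
\pi\colon U\longrightarrow\R^5,
\qquad
\pi(x)=2x^*x-|x|^2I .
\]
Then \(|\pi(x)|\le|x|^2\), with equality exactly when \(x\) has rank at most one. The Gram matrix \(x^*x\) determines the orbit of \(x\), and \(x\mapsto x^*x\) is a submersion at matrices of rank two. This gives the first two of the following properties. The third is standard, and the fourth follows from (ii), (iii) and homogeneity.
\begin{enumerate}
\item[(i)] The fibres of \(\pi|_{S(U)}\) are the \(\Sp(n)\)-orbits.
\item[(ii)] The map \(\pi|_{S(U)}\) is a submersion where \(|\pi|<1\).
\item[(iii)] Right multiplication by \(\Sp(2)\) commutes with \(\Sp(n)\) and covers the action on \(\R^5\) given by the double covering \(\Sp(2)\to\SO(5)\).
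\item[(iv)] The map \(\pi\) is a submersion on \(U\setminus\{0\}\).
\end{enumerate}

\subsection{Twists from fibre homotopy trivialisations}

Let \(r\ge2\) be even. Let \(\xi\) be a Euclidean spin vector bundle of rank five over \(S^r\), together with a map \(S(\xi)\to S^4\) of degree one on each fibre. Write \(S^r=D\cup D'\) as a union of closed hemispheres. After a homotopy, we can extend the map to a smooth map \(F\colon\xi\to\R^5\) such that:
\begin{enumerate}
\item[(a)] \(F(z)=|z|F(z/|z|)\) and \(|F(z)|=|z|\) for \(|z|\ge\frac12\), and \(|F(z)|<1\) for \(|z|<1\);
\item[(b)] \(F\) is a linear isometry on each fibre over a neighbourhood of \(D'\);
\item[(c)] \(0\) is a regular value of \(F\).
\end{enumerate}
To do this, make the map linear near \(D'\), extend it conically, and smooth and perturb it near the zero section. The projection \(F^{-1}(0)\to S^r\) is a degree-one normal map. Let \(s(F)\) be its surgery obstruction.

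\begin{proposition}\label{prop:biaxial}
For every \(n\ge2\), there is an orientation-preserving \(\Sp(n)\)-twist \(\sigma\) of \(S(\R^{r-1}\oplus U)\) such that \(\Sigma_\sigma\) is \(\pm s(F)\) times the Milnor or Kervaire sphere of dimension \(8n+r-1\).
\end{proposition}

\begin{proof}
\emph{Step 1: the pullback.}
Put
\[
W=\{(z,x)\in\xi\times D(U):F(z)=\pi(x)\},
\qquad
E=W\cap(\xi\times S(U)).
\]
The defining equation is transverse at \(x=0\) by (c), and at \(x\ne0\) by (iv). It is also transverse on \(\xi\times S(U)\). Where \(|\pi(x)|<1\), this follows from (ii). Where \(|\pi(x)|=1\), the directions tangent to \(S^4\) are supplied by (iii), and the radial direction by (a). Thus \(W\) is a manifold with boundary \(E\), and it is compact by (a). The projection
\[
f\colon W\longrightarrow S^r\times D(U)
\]
is a degree-one normal map, and it is a diffeomorphism over \(D'\times D(U)\).

Let \(W_0\) be the part of \(W\) over \(D\), with corners rounded. Its boundary is
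\[
\Sigma=E|_D\cup\bigl(\partial D\times D(U)\bigr).
\]

\emph{Step 2: the twist.}
Trivialise \(\xi|_D\) isometrically, and write \(F_y\colon\R^5\to\R^5\) for the restriction of \(F\) to the fibre over \(y\in D\). We may assume that \(F_{y_0}=\mathrm{id}\) for some \(y_0\in\partial D\). Then
\[
E|_D=\{(y,z,x)\in D\times\R^5\times S(U):F_y(z)=\pi(x)\}.
\]
Each coordinate field \(\partial_j\) on \(D\) lifts to a vector field \((\partial_j,0,\dot x)\) on \(E|_D\). Indeed, we must solve
\[
d\pi(\dot x)=\partial_jF_y(z),\qquad\dot x\in T_xS(U).
\]
For \(|z|<1\), a smooth solution exists by (ii). For \(|z|>\frac12\), the right-hand side is orthogonal to \(F_y(z)\ne0\). It is then the image of \(F_y(z)\) under a smoothly varying element of \(\mathfrak{so}(5)\), and (iii) gives a solution. A partition of unity and averaging over \(\Sp(n)\) produce invariant lifts.

These lifts define a connection on \(E|_D\to D\). Parallel transport along segments starting at \(y_0\) gives an equivariant trivialisation \(E|_D\cong D\times S(U)\) that preserves the coordinate \(z\). For \(y\in\partial D\), the coordinate \(x\) identifies \(E_y\) with \(S(U)\). We therefore obtain a smooth family of equivariant diffeomorphisms \(\tau_y\) of \(S(U)\) with
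\[
\pi\circ\tau_y=F_y\circ\pi,\qquad\tau_{y_0}=\mathrm{id}.
\]
Since \(\xi\) is spin, the map \(\partial D\to\SO(5)\), \(y\mapsto F_y\), lifts to \(\Sp(2)\). By (iii), there are equivariant linear isometries \(\ell_y\) of \(U\) with \(\pi\circ\ell_y=F_y\circ\pi\) and \(\ell_{y_0}=\mathrm{id}\). By (i), each \(\sigma_y=\ell_y^{-1}\tau_y\) is a twist. As \(\ell_y\) extends over \(D(U)\),
\[
\Sigma\cong\bigl(D\times S(U)\bigr)\cup_{(y,x)\mapsto(y,\sigma_yx)}\bigl(\partial D\times D(U)\bigr).
\]

Precompose the family with a smooth self-map of \(\partial D\) that is homotopic to the identity and sends a neighbourhood of a hemisphere to \(y_0\). This changes the gluing map by an isotopy. Afterwards \(\sigma_y=\mathrm{id}\) outside a compact subset of the interior of a disk \(D^{r-1}\subset\partial D\). Thus \(\Sigma\) is obtained from the standard sphere \(\partial(D\times D(U))\) by cutting along \(D^{r-1}\times S(U)\) and regluing by this family.

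Push \(D^{r-1}\) to the equatorial disk of \(D\). The cut then lies in the equatorial sphere
\[
\partial\bigl(D^{r-1}\times D(U)\bigr)\cong S(\R^{r-1}\oplus U).
\]
Extending the family by the identity gives an orientation-preserving twist \(\sigma\) of this sphere, and \(\Sigma\cong\Sigma_\sigma\). The same passage from a family to a two-disk description appears in \cite[\S3.3]{DHZ}.

\emph{Step 3: the surgery obstruction.}
By Step~2, \(E\to S^r\) is a sphere bundle. The map \(f\colon E\to S^r\times S(U)\) is a diffeomorphism on one fibre, so it is a homotopy equivalence. The circle of complex scalar matrices in \(\Sp(n)\) acts freely on both sides. Hence the induced map
\[
E/S^1\longrightarrow S^r\times\CP^{4n-1}
\]
is also a homotopy equivalence.

On \(\CP^{4n}=P(U\oplus\mathbb C)\), define \(\widehat\pi[x:\zeta]=\pi(x)\), where \(|x|^2+|\zeta|^2=1\). By the transversality established in Step~1,
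\[
\widehat W=\{(z,q)\in\xi\times\CP^{4n}:F(z)=\widehat\pi(q)\}
\]
is a closed submanifold with framed normal bundle. Its projection \(\widehat f\) to \(S^r\times\CP^{4n}\) is a degree-one normal map. The proper maps \(F(z)-c\,\widehat\pi(q)\), \(0\le c\le1\), give a normal cobordism from \(\widehat f\) to
\[
F^{-1}(0)\times\CP^{4n}\longrightarrow S^r\times\CP^{4n},
\]
after a perturbation to achieve transversality. By the product formulas, \(\widehat f\) has obstruction \(s(F)\).

The map \(x\mapsto[x:\sqrt{1-|x|^2}]\) exhibits \(\widehat W\) as \(W\) with the circle orbits in its boundary collapsed. For small \(\varepsilon>0\), the part of \(\widehat W\) where \(|x|\ge1-\varepsilon\) is therefore the mapping cylinder of \(E\to E/S^1\). On this part, \(\widehat f\) is a homotopy equivalence of pairs onto the corresponding part of the target. The remainder is \(W\) with a collar removed. By additivity, \(f\) has obstruction \(s(F)\).

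Since \(f\) is a diffeomorphism over \(D'\times D(U)\), the normal map \(W_0\to D\times D(U)\) also has obstruction \(s(F)\). Its target is a disk, and \(\partial W_0\cong\Sigma_\sigma\). This proves the proposition.
\end{proof}

\subsection{Proofs of the main results}

The chain \(\Sp(1)\subset\dots\subset\Sp(n)\) has length \(n\), and \(\R^{r-1}\oplus U\) has \(r-1\) fixed directions. Theorem~D thus applies to the twists of Proposition~\ref{prop:biaxial} whenever
\begin{equation}\label{eq:range}
2\le n\le r .
\end{equation}

\begin{proof}[Proof of Theorem~A]
Take \(\xi\) trivial. An element of \(\pi_r(\Omega^4S^4,\mathrm{id})\cong\pi_{r+4}(S^4)\) defines a map \(S(\xi)\to S^4\) of degree one on each fibre. For \(r\equiv2\pmod4\), the obstruction \(s(F)\) is the Kervaire invariant of its stable class.

The stable classes \(\eta^2\) and \(\nu^2\) have Kervaire invariant one \cite{Br69}. They are represented in \(\pi_6(S^4)\) and \(\pi_{10}(S^4)\) by composites of Hopf maps and their suspensions. Proposition~\ref{prop:biaxial}, with \(r=2\) and \(r=6\), therefore gives the Kervaire spheres of dimensions \(8n+1\) and \(8n+5\). In the range \eqref{eq:range}, the dimensions are \(17\) for \(r=2\), and \(21,29,37,45,53\) for \(r=6\). Theorem~D gives the metrics. Among these dimensions, only \(29\) has the form \(2^j-3\), so the other five spheres are exotic.
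\end{proof}

\begin{proof}[Proof of Theorem~B]
Let \(SG_5\) be the space of degree-one self-maps of \(S^4\). The evaluation fibration \(SG_5\to S^4\) and the tables in \cite{To} give
\[
\pi_3(SG_5)\cong\pi_7(S^4)/\langle[\iota_4,\iota_4]\rangle\cong\pi_8(S^5)\cong\Z/24 .
\]
The sum of the quaternionic Hopf bundle over \(S^4\) and a trivial line has \(p_1=\pm2\). Let \(\xi\) be \(24\) times this bundle in \(\pi_3(\SO(5))\). It is spin and fibre homotopically trivial, and \(p_1(\xi)=\pm48\).

The manifold \(F^{-1}(0)\) has trivial normal bundle in \(\xi\) and maps to \(S^4\) with degree one. Its first Pontryagin number is thus \(\pm48\), so its signature is \(\pm16\) and \(s(F)=\pm2\). By Proposition~\ref{prop:biaxial}, \(\Sigma_\sigma\) generates \(2\,bP_{8n+4}\). Every power \(\sigma^j\) is a twist of the same sphere, and \(\Sigma_{\sigma^j}=j\,\Sigma_\sigma\) in \(\Theta_{8n+3}\). The range \eqref{eq:range} is \(n=2,3,4\), and Theorem~D gives the result in dimensions \(19\), \(27\) and \(35\).
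\end{proof}

\begin{proof}[Proof of Corollary~C]
The cokernel of the \(J\)-homomorphism vanishes in degree \(27\) \cite{IWX}, so \(\Theta_{27}=bP_{28}\). Theorem~B covers its subgroup of index two.
\end{proof}

\begin{remark}[The hypothesis on fixed directions]\label{rem:limit}
The statement one would like is Theorem~D with no condition on \(V^G\). By Proposition~\ref{prop:biaxial}, it would give positive sectional curvature on every Kervaire sphere of dimension at least \(17\), and on all of \(2\,bP_{8n+4}\) for every \(n\ge2\). We neither prove nor disprove it.

Our construction requires \(k\) pairwise obtuse vectors \(w_i\) in the open half-space \(d\Phi_0<0\). Such vectors are linearly independent, so this choice of functions cannot work with fewer fixed directions. The odd multiples of the Milnor sphere in Theorem~B are not reached either.
\end{remark}

\end{document}
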